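# Tilings of space by congruent tetrahedra: the face-to-face case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all tetrahedra whose congruent copies, mirror images included, tile Euclidean 3-space face-to-face. They are the Hill tetrahedra, a one-parameter family of halves of Hill tetrahedra, and three sporadic tetrahedra. In particular, each of them admits a periodic tile-transitive tiling.

*Keywords:* space-filling tetrahedron, classification, Hill tetrahedron, dihedral angle, irrational angle.

*MR Subject Classification:* 52C22, 05B45

## 1. Introduction

The question of which tetrahedra fill space goes back to Aristotle; see [12] for its history. Sommerville [13] found four that tile face-to-face without mirror images, and Edmonds [6] completed the proof that there are no others. With mirror images there are infinitely many, beginning with the family of Hill [8]. Further space-fillers appear in [1, 5, 7].

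Bongiovanni, Diaz, Kakkar and Sothanaphan [2] settled several edge-length patterns and found the face-to-face tile of least surface area, without completing the classification. The tetrahedra with rational dihedral angles were listed in [9] and tested as tiles in [3]. To our knowledge, the face-to-face classification with mirror images has remained open. We complete it here.

In this paper a *tiling* is a face-to-face tiling of $\mathbb R^3$ by congruent copies of a tetrahedron $T$, with reflections allowed. Angles are in degrees, and $[XY]$ is the dihedral angle along the edge $XY$.

Take independent unit vectors $e_1,e_2,e_3$ with equal pairwise inner products, and put $P_i=P_{i-1}+e_i$. The *Hill tetrahedron* $H(\alpha)=P_0P_1P_2P_3$, where $30<\alpha<90$, has
$$[01]=[23]=\alpha,\quad [12]=180-2\alpha,\quad [02]=[13]=90,\quad [03]=60.$$
Its half-turn axis joins the midpoint $M$ of $P_0P_3$ to the midpoint $N$ of $P_1P_2$.

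**Theorem.** *A tetrahedron tiles space face-to-face if and only if it is similar to one in Table 1.*

| Tile | Description |
|---|---|
| $H(\alpha)$ | $P_0P_1P_2P_3$, for $30<\alpha<90$ |
| $K(\alpha)$ | the half $P_0P_1P_2M$ of $H(\alpha)$, for $30<\alpha<90$ |
| $L$ | the half $P_0P_1NP_3$ of $H(45)$ |
| $S_2$ | a half of $H(60)$, cut by a plane of symmetry |
| $S_4$ | the cone from the centroid of $H(60)$ over a face |

*Table 1. Two families and three sporadic tetrahedra.*

Sommerville's four tiles are $H(60),S_2,K(45),S_4$, and both kinds of halves occur in [7]. Thus the tiles are known, and the new result is that the list is complete.

The method is that of Liao, Qian, Wang and Xu [10] for spherical quadrilaterals. They record each vertex as an integer vector, balance these vectors against the angles of one tile, and observe that an irrational angle confines the vectors to a proper subspace. We apply this to the edges of a spatial tiling. The vector notation, and the passage to a tiling in which every type has positive density, come from Rao [11]. Linear conditions on dihedral angles were also used in [2, 3].

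### Outline of the paper

Section 2 sorts tilings by the faces across which a neighbor can differ from the mirror image. Sections 3–6 treat the cases in which no such face is equilateral, and Section 7 excludes the rest. The tilings are constructed in Section 8.

## 2. Basic Facts

An angle is *rational* if it is a rational number of degrees. Twice its cosine is then an algebraic integer. A *submultiple* is an angle $180/n$ with $n\ge2$, so its cosine is one of $0,\ 0.5,\ 0.707,\ 0.809,\dots$. Decimals are rounded.

The dihedral angles $x,y,z$ at a vertex are the angles of a spherical triangle. If $\varphi$ is the face angle between the edges carrying $x$ and $y$, then
$$x+y+z>180,\quad |x-y|<180-z,\quad \cos z=\sin x\sin y\cos\varphi-\cos x\cos y.\tag{2.1}$$
The phrase "by the vertex $X$" refers to the first inequality at $X$.

Congruent faces $PQR$, $PQS$ have $\{PR,QR\}=\{PS,QS\}$, so a symmetry of $T$ exchanges them. Hence the neighbor of $T$ across a face is the mirror image of $gT$, for an isometry $g$ preserving that face and each side of its plane. The neighbor is *twisted* if $gT\neq T$.

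A face of $T$ is *active* if a twisted neighbor occurs across some copy of it in the tiling. Otherwise it is a *mirror*. Congruent faces are not distinguished. An active face is isosceles. Unless it is equilateral, a twist exchanges its legs and preserves its base. We say that a face *holds* its edge $e$ if it is a mirror, or if it is isosceles, not equilateral, and has base $e$.

**Lemma 1.** *If both faces at $e$ hold $e$, then $[e]=360/n$. This is a submultiple unless $T$ is symmetric in the plane bisecting $[e]$.*

*Proof.* Only copies of $e$ meet at such an edge. If the two faces are not congruent, they alternate, so $n$ is even. If they are congruent, they are mirrors, because exchanging the ends of a common base is a symmetry. A product of $n$ reflections then preserves $T$, and for odd $n$ it is a reflection. ∎

The *figure* of an edge of the tiling counts how often each edge of $T$ occurs there. Edges related by a symmetry are counted together. The *tile vector* is the same count for the six edges of one tile. The edges of $T$ split into *classes*, with each figure involving only one class.

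If one face at $e$ holds $e$ and the other is not congruent to it, the copies of $[e]$ in a figure come in adjacent pairs. When all counts are even, we halve them and write the angle sum as $180$.

**Lemma 2 (Balance Lemma).** *Every tiling has a limit, of congruent copies of itself, in which the tile vector is a combination of all the figures with positive coefficients.*

*Proof.* There are finitely many figures. Counting in a sequence of growing balls expresses the tile vector as a combination of figures, with their densities as coefficients. If one density is zero, arbitrarily large balls avoid that figure. By compactness some limit tiling has fewer figures. Repeat. ∎

Mirrors remain mirrors in the limit. **From now on the tiling is balanced in this sense.** "By balance" means that a linear function which vanishes at the tile vector, and is positive at one figure, is negative at another.

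**Lemma 3 (Irrational Angle Lemma, after [10]).** *If a class has two angles and one is irrational, then its only figure is a multiple of its tile vector.*

*Proof.* Two independent figures would make both angles rational. Now use Lemma 2. ∎

**Lemma 4 (Pair Lemma).** *Suppose two angles $x>y$ have tile vector $(1,1)$ and figures $ax+by=180$, one of which has $a,b\ge1$. Then either $x+y=180$ and $(1,1)$ is the only figure, or $x\le90$. If $x\le 90<x+y$, then $(x,y)$ is one of the **special pairs***
$$(90,\tfrac{90}n),\ n\ge2;\qquad (90-\tfrac{90}n,\tfrac{180}n),\ n\ge4;\qquad (60,40).$$

*Proof.* If $x+y=180$, any other figure has $a=0$, so there is none by balance. Otherwise some figure has $a\ge b$, hence $a\ge2$, and $x\le90$.

Let $x+y>90$. No figure has $a=b$ or $a,b\ge2$, so there are figures with $a>b$ and with $a<b$. As $x>45$, the former is $2x=180$, $3x=180$ or $2x+y=180$. In the first two cases, the figure with $a,b\ge1$ gives $y=90/n$ or $y=40$. In the third, the figure with $a<b$ is $by=180$ or $x+by=180$, so $y=180/n$. ∎

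A special pair has $y\le45<x$. Its sum exceeds $120$ only for $(90,45)$. It has $2x+y\le180$ unless $x=90$. Those with $y>30$ are
$$(90,45),\quad(67.5,45),\quad(72,36),\quad(60,40).\tag{2.2}$$

**Lemma 5.** *Let $T=OABC$ have $AB=AC$. Put $x=[AB]$, $y=[AC]$, $u=[BC]$, $p=[OA]$, $q=[OB]$, $r=[OC]$. Then*
$$\cos q\sin y-\cos r\sin x=\cos u\sin(x-y),\tag{2.3}$$
$$2(\cos q+\cos x\cos u)(\cos r+\cos y\cos u)=-\sin^2u\,\big(\cos(x+y)+\cos p\big).\tag{2.4}$$
*If $u=90$, then $q,r\neq90$. If $x=y$, then exchanging $B,C$ is a symmetry. If $x+y=180$, we call the face **flat**, and then*
$$\cos q-\cos r=2\cos u\cos y,\qquad \cos q+\cos r=2\sin u\sin\tfrac p2.\tag{2.5}$$

*Proof.* Let $\varphi<90$ be the base angle of $ABC$. By (2.1) at $B,C,A$,
$$\sin u\cos\varphi=\frac{\cos q+\cos x\cos u}{\sin x}=\frac{\cos r+\cos y\cos u}{\sin y},$$
$$2\cos^2\varphi\sin x\sin y=-\cos(x+y)-\cos p.$$
These give (2.3)–(2.5). If $u$ and one of $q,r$ are $90$, then (2.3) makes $OBC$ perpendicular to all other faces, which is impossible. If $x=y$, the foot of $O$ lies on the axis of $ABC$. ∎

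Thus the two legs of an active non-equilateral face have different angles, and some figure contains both.

**Lemma 6.** *A flat face as above, with $OA=1$, has coordinates*
$$A=0,\quad O=(1,0,0),\quad B=(\lambda,\mu,\nu),\quad C=(-\lambda,-\mu,\nu).$$
*With $\tau=\mu^2/\nu^2$ and $\kappa=\lambda^2+\mu^2$, the angle $[BC]$ is acute and*
$$\tan^2\tfrac{[OA]}2=\tau,\qquad \tan^2[BC]=\frac\tau\kappa,\qquad \cos[OC]=\frac{\tau-\lambda}{\sqrt{(\tau+1)(\tau+\kappa)}}.$$
*The union of $T$ and its twisted neighbor is the tetrahedron $T'=OO'BC$, where $O'=-O$.*

*If $ABC$ is active and $OAB,OAC$ are mirrors, the tiles pair up into a tiling by $T'$, in which $OO'B$ and $OO'C$ are mirrors.*

*Proof.* Flatness puts the foot of $O$ on the external bisector at $A$. So $OA$ is perpendicular to the axis of $ABC$, which gives the coordinates. The formulas follow from the face normals $(0,\nu,\pm\mu)$, $(\mu,-\lambda,0)$, $(\mu\nu,-\lambda\nu,\mu)$.

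Under the last hypothesis, Lemma 4 shows that the angles around each leg are $x,x,y,y$, with equal angles meeting along mirrors. Hence every neighbor across $ABC$ is twisted. Reflection in a mirror therefore takes pairs to pairs. ∎

**Lemma 7.** *Suppose two edges with dihedral angle $y$ meet at a face angle $60$, and the third dihedral angle at that vertex is $p=360/n$. Then either $(p,y)=(60,90)$, or $\cos^2y\in\{\frac{3-\sqrt5}6,\frac13,\frac23\}$ and $y$ is irrational.*

*Proof.* By (2.1), $3\cos^2y=1-2\cos p$, so $p\in\{60,72,90,120\}$. In the last three cases $4\cos^2y$ is not an algebraic integer. ∎

**Lemma 8.** *If at least two faces are active and no equilateral face is active, the active faces are as in Table 2.*

| Name | Equal edges | Active faces |
|---|---|---|
| path I | $P_0P_1=P_1P_2=P_2P_3$ | $012,\ 123$ |
| path II | as in I, and $P_0P_2=P_0P_3$ | $012,\ 123,\ 023$ |
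| path III | as in I, and $P_0P_2=P_0P_3=P_1P_3$ | all |
| chain | $P_0P_1=P_1P_2$, $MP_1=MP_2$ | $012,\ 12M$ |
| cycle | $OA=AC$, $OB=BA$, $OC=CB$ | the three at $O$ |
| star | $OA=OB=OC$ | two or three at $O$ |

*Table 2. Configurations of active faces.*

*Proof.* Two active faces cannot share their base, since the twist would be a symmetry. Their common edge is therefore a base and a leg (chain), or a leg of both with different apexes (path I), or a leg of both with the same apex (star).

Let the three faces at $O$ be active. If two have apex $O$, we get the star. If none has, their bases are the three edges at $O$, giving the cycle. If only $OBC$ has apex $O$, the other two bases cannot be $OB$ and $OC$, since exchanging $B,C$ would be a symmetry. This leaves path II.

Suppose the fourth face is also active. For the star, its twist would be a symmetry. For the cycle, an active face would be equilateral. For path II, we get path III. ∎

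## 3. Tilings with at most one active face

By Coxeter [4], the tetrahedra whose dihedral angles are all submultiples are $H(45)$, $H(60)$ and $S_2$. Their diagrams are a path with labels $4,3,4$, a cycle, and a three-pointed star with labels $3,3,4$. We call them *Coxeter tetrahedra*.

**Proposition 9.** *If no face is active, then $T$ is a Coxeter tetrahedron or $K(45)$.*

*Proof.* By Lemma 1, every angle is $360/n$, and each edge with odd $n$ lies in a plane of symmetry. Two adjacent odd edges would give an equilateral face with three equal rational angles. By Lemma 7 these would be right angles, which is impossible.

So there are at most two odd edges, and two such edges are opposite. Cutting along their planes gives a Coxeter tetrahedron, in whose diagram each cut is an end node with an odd label. Two cuts would give a path with odd end labels, which does not occur. One cut gives $S_2$, whose double is $K(45)$. ∎

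**Remark 10.** Of these four tetrahedra, only $H(45)$ and $H(60)$ have half-turn symmetries. Cutting them along a plane through an edge and a half-turn axis gives $K(45)$, $L$, $K(60)$ or $S_2$.

**Proposition 11.** *If exactly one face is active and it is not equilateral, then $T$ is in Table 1.*

*Proof.* Use the notation of Lemma 5, with $x>y$. As $T$ has no symmetry, $p,q,r,u$ are submultiples. If the face is flat, all faces of $T'$ in Lemma 6 are mirrors, and Remark 10 applies.

Otherwise $(x,y)$ is special, by the vertex $A$. The vertex $C$ gives $r+u>135$. Hence $\{r,u\}=\{90,60\}$, and so $y>30$. By (2.3),
$$\cos q=\frac{\sin x}{2\sin y}\quad(u=90),\qquad \cos q=\frac{\sin(x-y)}{2\sin y}\quad(u=60).$$
We go through (2.2).

- For $(90,45)$, $T$ is a Coxeter tetrahedron.
- For $(67.5,45)$ and $(60,40)$, $\cos q$ is $0.653$, $0.271$, $0.674$ or $0.266$, so $q$ is not a submultiple.
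- For $(72,36)$, $q=36$ or $60$. The left side of (2.4) is $0.81$ or $0.53$, while the right side is at most $0.31$. ∎

## 4. Tilings with a path of three equal edges

Put $x=[01]$, $y=[12]$, $z=[23]$, $u=[02]$, $v=[13]$, $w=[03]$. By (2.3),
$$\cos w\sin y-\cos z\sin x=\cos u\sin(x-y),\tag{4.1}$$
$$\cos w\sin y-\cos x\sin z=\cos v\sin(z-y).\tag{4.2}$$
Subtracting gives
$$\frac{\sin(x-y)}{\cos(x-y)+\cos v}=\frac{\sin(z-y)}{\cos(z-y)+\cos u},$$
where the denominators are positive by (2.1). Hence $x-y$ and $z-y$ have the same sign. Each side increases with its angle difference, so $x=z$ if and only if $u=v$. In that case $T$ has a half-turn symmetry.

Let $e_i=P_i-P_{i-1}$. If $u=90$, then $e_1-e_2$ is normal to the face $023$, so $e_1\cdot e_3=e_2\cdot e_3$. Similarly, $v=90$ gives $e_1\cdot e_2=e_1\cdot e_3$. Therefore
$$u=v=90\ \Longrightarrow\ P_0P_1P_2P_3\text{ is a Hill tetrahedron.}\tag{4.3}$$

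For paths I and II, the angles $x$ and $z$ come in pairs. The count of $y$ is even too. Indeed, as we go around an edge, the apex of the faces $012$, $123$ changes ends exactly when we pass a $y$. So the figures are $ax+by+cz=180$.

If $T$ has no symmetry, the tile vector is $(1,1,1)$, and $a,c\ge1$ forces $b\ge1$. If $T$ has the half-turn symmetry, we take $c=0$ and the tile vector $(2,1)$.

**Lemma 12.** *Consider path I or II, and put $\sigma=x+y+z$.*

1. *If $\sigma\le180$, then $x<u$, $z<v$, $2u+w>180$ and $2v+w>180$.*
2. *If $\sigma>180$, then $x,z\le90$.*
3. *If $\sigma>180$ and $u,v,w\le90$, then up to reversing the path one of the following holds:*
   - *(i) $x=90$, $y=90/n\le45$, and $z=90$ or $90-y/2$;*
   - *(ii) $x+y=180$, $x=180/n\le60$, and $z=x/c$ for an integer $c$.*
4. *Case (ii) is impossible if $v$ is a submultiple and $u$ is rational.*

*Proof.* Part 1 follows from the four vertices.

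Let $\sigma>180$. No figure contains all three edges. Since both faces are active, there are *mixed* relations $ax+by=180$ and $b'y+cz=180$ with positive coefficients. By balance some figure has $a>b$, and it has $c=0$ and $a\ge2$. The same holds for $z$, proving part 2.

In part 3, the vertices $P_1,P_2$ give $x+y>90$ and $y+z>90$. The figure just found thus has $b\le1$. So each of $x,z$ has the form
$$180/a\quad\text{or}\quad(180-y)/a,\qquad a\ge2.\tag{4.4}$$

Suppose $x,z>y$. Then $x,z\in\{90,\,60,\,90-y/2\}$. If $x=60$, its mixed relation gives $y=40$. Then $z=90$ has no mixed relation, and the other values give $\sigma<180$. So $x\neq60$, and likewise $z\ne60$. As $\sigma>180$, one of them is $90$, and its mixed relation gives (i).

Suppose $z\le x<y\le90$. Then $x>45$, so $x=60$ or $90-y/2$ by (4.4). The first value has no mixed relation, and the second gives $\sigma\le180$.

Suppose $x,z<y$ and $y>90$. The mixed relations are $ax+y=y+cz=180$. As $\sigma>180$, we may assume $a=1$. Then (4.4) gives (ii).

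For part 4, equation (4.2) becomes
$$\cos w\sin x=\cos x\sin z-\cos v\sin(x+z).$$
Since $z\le x$, we have $\sin(x+z)\ge2\cos x\sin z$. If $v\le60$, this forces $v=60$, $z=x$ and $w=90$. Then $u=60$, and (2.5) gives $z=30$, contradicting the vertex $P_3$.

If $v=90$, then $\cos w=\cot x\sin z$. The vertex $P_3$ gives $\cos w<\sin z$, so $x=60$. Now (2.5) reads
$$\cos u=\cos z-\tfrac1{\sqrt3}\sin z,\qquad \sqrt2\sin u=\cos z+\tfrac1{\sqrt3}\sin z.$$
Eliminating $u$ gives $z=30$. Hence $\cos u=1/\sqrt3$, and $u$ is irrational. ∎

**Proposition 13.** *For path I, either $T$ is a Coxeter tetrahedron or $u=v=90$.*

*Proof.* Here $u,v,w$ are submultiples. By Lemma 5, $w=90$ implies $u,v\le60$.

**Case $\sigma\le180$.** Unless $u=v=90$, Lemma 12 gives $w=90$ and $u=v=60$. Then $x=z$, and (4.1) becomes $\sin(y-x)=\sin2x$. As $\sigma\le180$, we get $y=3x$ and $x\le36$. Equation (2.4) becomes
$$\cos x\,(\cos x+\tfrac12\cos3x)=-\tfrac34(\cos4x+\tfrac12).$$
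The left side exceeds $\frac12$ and the right side is below $\frac14$, a contradiction.

**Case $\sigma>180$.** We may assume (i). Let $z=90$. Then $u=v$, and the vertex $P_1$ gives $v>90-y$. So either $u=v=90$, or $u=v=60$ and $y=45$. In the latter case $T$ is a Coxeter tetrahedron.

Let $z=90-y/2$. The vertex $P_2$ gives $u=90$. Then (4.1) gives $\cos w=1/(2\cos\frac y2)\in(0.5,0.55)$, a contradiction. ∎

**Proposition 14.** *For path II, $T$ is in Table 1.*

*Proof.* The angle $v$ is a submultiple, and Lemma 4 applies to $u,w$. Also $x\ne z$, since the half-turn would exchange the active face $023$ with the mirror $013$.

**Case $u+w=180$.** Apply Lemma 6 with $(O,A,B,C)=(P_1,P_0,P_2,P_3)$. The equal edges give $\kappa=\frac14$ and $\nu^2=2\lambda-\frac14$. If $v=90$, then $T'$ is a Hill tetrahedron by (4.3), and $T$ is some $K(\alpha)$.

Let $v\le60$. If $\tau\le1$, then $\lambda\ge\sqrt{3/2}-1$. The formula for $\cos v$ increases with $\tau$ where it is positive, so $\cos v\le(1-\lambda)/\sqrt{5/2}<\frac12$. Hence $\tau>1$. Then $x>90$ and $\tan^2z>4$, so $z>v$. This contradicts parts 1 and 2 of Lemma 12.

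**Case $u,w\le90$.** Lemma 12 gives $x\le90$, so $u,w$ form a special pair by the vertex $P_0$. If $\sigma\le180$, then $2u+w>180$ forces $u=90$ and $w\le45$. Then $2v+w>180$ forces $v=90$, and (4.3) applies.

Let $\sigma>180$. The vertex $P_0$ gives $x>45$. Case (ii) is excluded by part 4, and its reverse would give $x=z=60$. So $\{x,z\}=\{90,\,90-y/2\}$ and $y\le45$. The vertex $P_2$ gives $u>45$, so $w\le45$.

If $z=90$, the vertex $P_1$ gives $v=90$, and (4.2) gives $\cos w<0.55$. If $x=90$, that vertex gives $v=90$ or $(v,y)=(60,45)$, and (4.2) gives $\cos w=0$ or $0.27$. Each contradicts $w\le45$. ∎

**Proposition 15.** *For path III, $T$ is a Hill tetrahedron.*

*Proof.* The edges form two paths, with edge lengths $1$ and $\ell$. Exchanging the paths if necessary, let $\ell>1$. With $D=\sqrt{(4-\ell^2)(4\ell^2-1)}$, the vertex figure at $P_0$ gives
$$\cos u=\ell(3-2\ell^2)/D,\qquad \cos x=(3\ell^2-2)/(\ell D).$$
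Thus $\cos u<\frac13$ and $x<u$, so $2u+w>180$.

As above, the long edges have figures $au+bw=180$ with tile vector $(2,1)$. One figure has $a\ge2b$, and it can only be $2u=180$. Since $u=v$, (4.3) applies. ∎

## 5. Tilings with a chain or a cycle

**Proposition 16.** *For the chain, $T$ is in Table 1.*

*Proof.* Put $x=[01]$, $y=[12]$, $s=[1M]$, $t=[2M]$, $u=[02]$, $w=[0M]$. The angles $u,w$ are submultiples, not both $90$. Lemma 4 applies to $x,y$ and to $s,t$. By (2.3),
$$\cos w\sin y-\cos t\sin x=\cos u\sin(x-y),\tag{5.1}$$
$$\cos x\sin t-\cos u\sin s=\cos y\sin(s-t).\tag{5.2}$$

If $s+t=180$, Lemma 6 gives a tiling by $T'=P_0P_1P_2P_3$. Here $P_0P_1=P_1P_2=P_2P_3$, the faces $013,023$ are mirrors, and $M$ is the midpoint of $P_0P_3$. Apply Proposition 9 or 13 to a balanced limit of this tiling. By Remark 10 and (4.3), $T$ is in Table 1.

Otherwise $s,t$ form a special pair, by the vertex $M$. By the vertex $P_1$, we have $x+y>90$.

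**Case $x,y$ special.** The vertex $P_1$ gives $s>45$, so $t\le45$. If $u=90$, then $w\le60$, and the vertex $M$ gives $(s,t)=(90,45)$. Then (5.2) gives $x=y$, which is impossible.

If $u\le60$, the vertex $P_2$ gives $y>75$, so $x\le45$. The vertex $P_0$ gives $u=60$, $w=90$ and $x>30$. Hence $(y,x)=(90,45)$, and (5.1) gives $t=60$, a contradiction.

**Case $x+y=180$.** Equation (5.2) becomes
$$-\cos y\cos(t-\tfrac s2)=\cos u\cos\tfrac s2.$$
As $y\neq90$, we get $u\ne90$. By (2.5),
$$(\cos t-\cos w)\cos(t-\tfrac s2)=2\cos^2u\cos\tfrac s2,\qquad \cos t+\cos w=2\sin u\sin\tfrac s2.$$
In particular $t<w$. If $w\le60$, then $(s,t,w)=(90,45,60)$ and $\sin u=0.854$, so $u$ is not a submultiple.

If $w=90$, the first equation reads
$$\cos(2t-\tfrac s2)=(4\cos^2u-1)\cos\tfrac s2.$$
Since $s\le90$, this forces $u=45$ or $60$. For $u=45$, we get $t=s/2$, and the second equation gives $\cos2t=\frac13$. For $u=60$, we get $2t=90+s/2$, and the second equation gives $\sin\frac s2=\frac13$. Both contradict the rationality of $s,t$. ∎

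**Proposition 17.** *The cycle does not occur.*

*Proof.* Lemma 4 applies to the three pairs
$$(X,x)=([OA],[AC]),\quad (Y,y)=([OB],[BA]),\quad (Z,z)=([OC],[CB]).$$
If no pair has sum $180$, all six angles are at most $90$. The vertices $A,B,C$ then show that all three pairs are special and that $x,y,z>45$. Hence $X,Y,Z\le45$, contradicting the vertex $O$.

So let $Y+y=180$. Apply Lemma 6 with $C,B,O,A$ in the roles of $O,A,B,C$. The equal edges give
$$\kappa=\lambda+\tfrac14,\quad \nu^2=\lambda-\tfrac14,\quad OA^2=1+4\lambda,\quad OB^2=2\lambda,\quad OC=1.$$
Thus $OA$ is strictly the longest edge at $O$. By cyclic symmetry no other pair has sum $180$, so $x,z\le90$.

These two inequalities mean $\lambda\le\tau\le1$, and $\tau\le1$ gives $\lambda^2\ge\frac12$. Hence $\tan^2X=\tau/\kappa>0.73$ and $\cos x<0.2$. So $X>40$ and $x>78$, and Lemma 4 forces $(x,X)=(90,45)$. But $x=90$ means $\tau=\lambda<\kappa$, so $X<45$. ∎

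## 6. Tilings with three equal edges at a vertex

Let $OA=OB=OC$, and let $\rho$ be the angle between these edges and the altitude from $O$. Number the sides $BC,CA,AB$, and the lateral faces over them, by $1,2,3$. Let $u_i$ be the dihedral angle along side $i$, let $A_i$ be the opposite angle of $ABC$, and let $2\psi_i$ be the apex angle of face $i$.

The planes through the altitude and the two legs of face $i$ make the same signed angle $\xi_i\in(-90,90)$ with that face. Thus
$$[OA]=\xi_2+\xi_3,\quad [OB]=\xi_1+\xi_3,\quad [OC]=\xi_1+\xi_2.$$
Right triangles give
$$\cot u_i=\tan\rho\cos A_i,\qquad \cos u_i=\sin\rho\sin\xi_i,\qquad \tan\psi_i=\tan\rho\cos\xi_i.\tag{6.1}$$
In particular, $u_i<90$ implies $\xi_i>90-u_i$.

If $\xi_1+\xi_2+\xi_3=180$, the formula for the circumradius of a spherical triangle gives the first equation below. The second then follows from (6.1).
$$\cot^2\rho=\cos\xi_1\cos\xi_2\cos\xi_3,\qquad \sin^2u_i=\frac{\cot\xi_i}{\cot\xi_1+\cot\xi_2+\cot\xi_3}.\tag{6.2}$$
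For $k=3,\dots,13$, the values of $\sin^2(180/k)$ are
$$.75,\ .5,\ .345,\ .25,\ .188,\ .146,\ .117,\ .095,\ .079,\ .067,\ .057.\tag{6.3}$$

**Proposition 18.** *For the star, $T$ is $K(45)$ or $S_4$.*

*Proof.* By Lemma 1, the $u_i$ are submultiples. If $n_i$ copies of face $i$ surround a lateral edge, its figure is $\sum n_i\xi_i=180$. The tile vector is proportional to $(1,1,1)$, with congruent faces counted together. The base is not equilateral, since some lateral face is active.

**Case $u_1=90$.** Then $\xi_1=0$ and $A_1=90$. By (2.1) at $A$,
$$\cos(\xi_2+\xi_3)=-\cos u_2\cos u_3<0.$$
If $\xi_2=\xi_3$, this angle is a submultiple in $(45,90)$. So it is $60$, whence $u_2=u_3=45$ and $T=K(45)$.

If $\xi_2<\xi_3$, they form a special pair. From $90-u_2<\xi_2\le45$ we get $u_2=60$ and $\xi_2>30$. The last three pairs in (2.2) give $\cos u_3=0.765$, $0.618$, $0.347$, a contradiction.

**Case all $u_i\le60$, and $\sum\xi_i=180$.** By (6.2), $\sum\sin^2u_i=1$. By (6.3), the $u_i$ are $45,30,30$. These determine $T$ through (6.1), so $T=S_4$.

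**Case all $u_i\le60$, and $\sum\xi_i\neq180$.** Suppose first that the base is scalene. We may assume $\xi_1>30$, $\xi_2>45$, $\xi_3>54$. Consecutive faces around an edge have different numbers. Hence a figure with three faces would give $\sum\xi_i=180$, and one with five or more would be too large.

So all figures have four faces, and balance gives $\sum\xi_i=135$. Some figure has $n_1\le1$. But $(1,2,1)$, $(1,1,2)$ and $(0,2,2)$ all have sums above $180$.

Now let $\xi_2=\xi_3=\xi\ne\xi_1$. Both values exceed $30$, and one exceeds $45$. The figures are $n_1\xi_1+n\xi=180$ with $n_1\le n$. None has $n=2n_1$, so by balance there are figures with $n<2n_1$ and with $n>2n_1$.

The former must be $(2,2)$, so $\xi_1+\xi=90$ and $30<\xi<60$. The latter must then be $(0,5)$. Thus $\xi=36$, $\xi_1=54$ and $u_2=60$. Now (6.1) gives $\cos u_1=0.688$, a contradiction. ∎

## 7. Tilings with an active equilateral face

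**Proposition 19.** *An equilateral face is never the only active face.*

*Proof.* Let the face be $ABC$. Put $x=[BC]$, $y=[CA]$, $z=[AB]$, $p=[OA]$, $q=[OB]$, $r=[OC]$. The figures are $ax+by+cz=180$. By (2.1),
$$\cos p=\tfrac12\sin y\sin z-\cos y\cos z,\quad\text{and cyclically.}\tag{7.1}$$
Since the face is active, $x,y,z$ are not all equal.

**Case $y=z\ne x$.** Here $p=360/n$, and $q$ is a submultiple. If $y=90$, then $\cos q=\frac12\sin x\in(0,\frac12)$, which is impossible. So $y$ is irrational by Lemma 7.

By Lemma 3 and the vertex $B$, we get $x+2y=180$. Then (7.1) gives $\cos q=\cos^3y$. By Lemma 7, $2\cos q$ is not an algebraic integer, a contradiction.

**Case $x,y,z$ distinct.** Now $p,q,r$ are submultiples. By the vertex $O$ we may assume $p=90$, that is, $\tan y\tan z=2$. A second right angle at $O$ would make two of $x,y,z$ equal. So $q,r\le60$, and (7.1) gives $\cos x\cos z<0$.

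If $y,z$ are obtuse, then $2a-b-c$ is positive at every figure, contradicting balance. So $x$ is obtuse and $y,z$ are acute. Thus $a\le1$ in every figure. By the vertex $A$, no figure contains all three angles.

Suppose $b+c\ge2$ whenever $a=1$. By balance the figures are exactly $(1,2,0)$ and $(1,0,2)$, which gives $y=z$. So we may assume $x+y=180$.

Then (7.1) gives $\cos^2y=2\cos r-1$ and $\cos q=2\cos y\cos z$. Hence $r<60$, and the vertex $O$ gives $q=60$ and $r\in\{45,36\}$. Combining $\cos y\cos z=\frac14$ with $\tan y\tan z=2$ gives
$$16\cos^4y-13\cos^2y+1=0.$$
Its roots $\cos^2y=0.726,\ 0.086$ differ from the required values $0.414,\ 0.618$. ∎

**Proposition 20.** *An equilateral face is never active together with another face.*

*Proof.* Suppose first that two faces are equilateral. Then $T$ has five equal edges, and the sixth lies on two mirrors. Let $\alpha$ be the angle between the equilateral faces, and $\beta$ the angle along the other four equal edges.

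By (2.1), $\tan\frac\alpha2\tan\beta=2$. So $\beta\neq90$, and $\beta$ is irrational by Lemma 7. Since $\alpha+2\beta>180$, Lemma 3 gives $\alpha+4\beta=360$. Then $\tan2\beta\tan\beta=-2$, which has no solution.

Now let only one face be equilateral. The other active face meets it along a leg, for otherwise its twist would be a symmetry. We may therefore assume $OA=OB=OC=BC=1$ and $AB,AC\ne1$. The base $ABC$ is a mirror, and $u_2,u_3$ are submultiples.

Use the notation of Section 6, with $w=u_1$. Since $\psi_1=30$, (6.1) gives
$$\cot\rho=\sqrt3\cos\xi_1,\qquad \cot w=\tfrac12\tan\xi_1.\tag{7.2}$$
If $j\in\{2,3\}$ and $u_j\le60$, then $\sin\xi_j\ge\frac12\sqrt{1+3\cos^2\xi_1}$. As $\xi_j<90$, it follows that
$$\xi_j>90-|\xi_1|.\tag{7.3}$$

The angle $w$ comes in pairs, each lying between two equilateral faces. The figures of the unit edges are therefore
$$n_1\xi_1+n_2\xi_2+n_3\xi_3+dw=180,$$
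where $2n_1$ counts the angles $[OB],[OC]$, and $2d$ counts $w$. The tile vector is proportional to $(2,2,2,1)$. Unless $AB=AC$, the counts of $[OA],[OB],[OC]$ in a figure have the same parity.

**Case $w\ge90$.** Here $u_2,u_3\le60$. Put $\eta=-\xi_1$, which is positive by (7.3). Then $180-w>90-\eta$ by (7.2), and $[OA]>90$ by the vertex $O$.

A figure containing $w$ has $d=1$, and its remaining angles sum to less than $180$. It cannot contain $[OA]$, since it would then contain either $[OA]$ twice or all three angles at $O$. If it had $n_1=1$, then $\xi_j=\eta+180-w>90$ for $j=2$ or $3$, which is impossible.

Thus $n_1\ge2d$ in all figures, and balance gives equality. So $[OA]$ occurs only by itself, and $[OA]=120$. The odd count forces $AB=AC$ and $\xi_2=\xi_3=60$. Now $w+2(60-\eta)=180$ gives $\eta<30$, whereas (7.3) gives $\eta>30$.

In the two remaining cases $w<90$, and we will see that $n_1\le1$ in every figure. By balance, some figure then has
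$$n_1=1,\quad d=0.\tag{7.4}$$

**Case $w<90$, $u_3=90$.** Here $\xi_3=0$, $AB=2\sin\rho>1$, and $\tan u_2=2\cos\rho$. Hence $u_2\le45$ and $\rho\ge60$, so $\xi_1>70$ and $\xi_2>45$.

A figure with $n_1\ge2$ would be $dw=2(90-\xi_1)$. But (7.2) gives $90-\xi_1<w<2(90-\xi_1)$. So $n_1\le1$, and the figure (7.4) is $\xi_1+2\xi_2=180$.

Thus $OAC$ is flat, and the coordinates of Lemma 6 give $AB^2+BC^2=4$. Hence $\rho=60$, $\cos\xi_1=\frac13$ and $\xi_1=2w$. By balance some figure has $n_1>n_2$, that is, $\xi_1+dw=180$. This makes $\xi_1$ rational, a contradiction.

**Case $w<90$, $u_2,u_3\le60$.** By (7.3), $[OB],[OC]>90$, so $n_1\le1$. Also $[OA]>60$, so the figure (7.4) contains $[OA]$ once or twice.

If it occurs once, then $\sum\xi_i=180$. By (6.2) and (7.2), $\tan\xi_2\tan\xi_3=\frac43$. Put $U=\sin^2u_2$ and $V=\sin^2u_3$, with $U\ge V$. Since $\sum_{i<j}\cot\xi_i\cot\xi_j=1$, (6.2) gives
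$$UV=3(U+V)(1-U-V).$$
This implies $\frac{12}{13}\le U+V<1$. By (6.3), $U=\frac34$. Then $V=0.198$, which is not in (6.3).

If it occurs twice, we may assume that $OAB$ is flat. Apply Lemma 6 with $C,O,B,A$ in the roles of $O,A,B,C$. Then $\lambda=\frac12$ and $\kappa+\nu^2=1$, so
$$\tan^2u_3=\frac{4\tau(1+\tau)}{1+4\tau},\qquad \tan u_2=\frac{\sqrt{12\tau}}{2\tau-1}.$$
The conditions $u_2,u_3\le60$ become $1+\frac{\sqrt3}2\le\tau\le1+\frac{\sqrt7}2$. On this interval both angles exceed $45$, so both must equal $60$. This happens only at opposite endpoints, a contradiction. ∎

## 8. Conclusion

Propositions 19 and 20 exclude active equilateral faces. Lemma 8 and Propositions 9, 11 and 13–18 then show that every face-to-face tile is in Table 1. Conversely, each tetrahedron in the table tiles space face-to-face.

1. **$H(\alpha)$.** Take the tetrahedra with vertices $P$, $P+e_i$, $P+e_i+e_j$, $P+e_1+e_2+e_3$, where $i\neq j$ and $P$ runs over the lattice spanned by the $e_i$. They form the standard triangulation. They are congruent because permuting the $e_i$ is an isometry.
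2. **$K(\alpha)$.** In this triangulation, copies of $P_0P_3$ meet only each other. Cut every tile through $P_1P_2$ and $M$.
3. **$L$.** In the reflection tiling by $H(45)$, copies of $P_1P_2$ meet only each other. Cut every tile through $P_0P_3$ and $N$.
4. **$S_2$.** This is a Coxeter tetrahedron, so it tiles by reflections.
5. **$S_4$.** Divide every tile of the reflection tiling by $H(60)$ into four cones from its centroid.

This proves the Theorem. In each subdivision, the symmetries that permute the pieces of a tile extend to the whole tiling. All five tilings are therefore periodic and tile-transitive, and no tetrahedron tiles space face-to-face only aperiodically.

The classification of tetrahedra that tile without the face-to-face condition is not settled here.
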